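\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\Hb}{\overline{\mathbb{H}}{}^3}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
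\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

\title{Hard triangulations of $3$-manifolds\\ detected by formulas of Polyak-Viro type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\footnotesize
We show that simplifying a triangulation of a closed $3$-manifold by Pachner moves can require a number of extra tetrahedra proportional to its size. In particular, $k$-hard triangulations exist for every $k$. The obstruction is a signed count of tetrahedra, which varies slowly because of a Stokes formula, and whose values on efficient triangulations have a gap. The examples are hyperbolic Dehn fillings of congruence manifolds.
\end{abstract}

\tableofcontents

\section*{Introduction}

By a theorem of U.~Pachner \cite{Pachner}, any two triangulations of a closed $3$-manifold are related by the local moves $1$--$4$, $2$--$3$, $3$--$2$ and $4$--$1$. S.~Matveev and R.~Piergallini showed that the middle two suffice for one-vertex triangulations with at least two tetrahedra \cite{Matveev,Piergallini}. Here a \textit{triangulation} $T$ is a finite collection of tetrahedra with faces glued in pairs, and its \textit{size} $|T|$ is the number of tetrahedra. To make a triangulation smaller, one may first have to enlarge it. One says that $T$ is \textit{$k$-hard} if the manifold has a smaller triangulation, but none can be reached from $T$ without exceeding the size $|T|+k$. This definition is used both for the class of all triangulations and for that of one-vertex triangulations.

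Hard triangulations have proved difficult to find. In a census of more than $81$ million one-vertex triangulations of closed orientable manifolds, B.~Burton never needed more than two extra tetrahedra, and he raised the question whether this behaviour is general \cite{Burton1,Burton2}. Recently A.~He and C.~Lunel found $2$-hard triangulations of the sphere, certified by exhaustive search. They leave open the problem of generating $k$-hard triangulations of $3$-manifolds \cite[Question~5 and Section~1.3]{HeLunel}. In higher dimensions, large lower bounds follow from undecidability \cite{Nabutovsky}, which is not available in dimension $3$. To our knowledge, the following basic question has remained open: is there a fixed number of extra tetrahedra that suffices for all $3$-manifolds?

We show that there is not, and that the number needed can be linear in the size.

\paragraph*{Theorem A.}\textit{There is a constant $c>0$, and there are closed orientable hyperbolic $3$-manifolds $N$ with one-vertex triangulations $T$ of arbitrarily large size, such that:
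\begin{enumerate}
\item $N$ has a one-vertex triangulation of size at most $|T|-c|T|^{5/6}$;
\item every sequence of Pachner moves from $T$ to a smaller one-vertex triangulation passes through a triangulation of size greater than $(1+c)|T|$.
\end{enumerate}
The same statement holds with the words ``one-vertex'' deleted throughout.}

\paragraph*{Theorem B.}\textit{There is a constant $c>0$, and there are cusped hyperbolic $3$-manifolds with two minimal ideal triangulations of arbitrarily large size $n$, such that every sequence of $2$--$3$ and $3$--$2$ moves between them passes through a triangulation of size greater than $(1+c)n$.}

\bigskip
In both theorems, triangulations are regarded up to combinatorial isomorphism. The manifold changes with the size, and the case of the sphere remains open.

Part of the proof has a parallel in knot theory. A Polyak-Viro formula \cite{PolyakViro} counts, with signs, the pieces of a knot diagram that match given patterns. A.~Mortier \cite{Mortier} treats all such counts, invariant or not, as $0$-cochains on the space of diagrams, and proves a Stokes formula that expresses their variation as a count on the \textit{germ} of each move. In Section~\ref{sec:stokes} we use this language for Pachner moves. The patterns are now tetrahedra in hyperbolic space, and the coboundary is the usual simplicial one. Volume is a closed formula, and we use it to measure the efficiency of a triangulation.

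In Section~\ref{sec:method} we study a formula which is not closed. It counts the tetrahedra that lie near those of a reference triangulation $A$. If the dual graph of $A$ is an expander, then on every efficient triangulation the count is close either to $0$ or to $|A|$. Since it changes by at most $5$ at each move, a path from one range to the other must pass through an inefficient triangulation. The last section applies this to congruence manifolds that have two different decompositions into regular ideal tetrahedra.

Several ingredients are borrowed. Straightening, and the propagation of almost regular tetrahedra by reflections, come from the Gromov-Thurston proof of Mostow rigidity \cite{Thurston}. They were applied to almost minimal cycles by D.~Jungreis \cite{Jungreis}; see also \cite{FGM}, on the non-uniqueness of such cycles in the commensurability class used here. That a manifold can have several regular ideal triangulations is known from \cite{FGGTV}. Lemma~\ref{lem:shell} is an elementary case of the repulsion arguments of homogeneous dynamics \cite{EskinMargulis}. Finally, the closest earlier result of the same kind concerns link diagrams: C.~Lunel, A.~de~Mesmay and J.~Spreer \cite{LMS} combine a sharp crossing bound with a continuity argument to show that splitting a diagram with $n$ crossings can require $\Omega(\sqrt n)$ extra crossings.

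\section{Triangulations from a cellular viewpoint}\label{sec:stokes}

\subsection{General principle}

Following \cite[Section~1.1]{Mortier}, we regard triangulations as cells, and moves as walls between them. A function on triangulations is then a $0$-cochain, and its coboundary records the jump across each wall. Cochains with zero coboundary are invariants. To separate two triangulations of the \textit{same} manifold inside the set of those of size at most $m$, it is enough to find a cochain with the following properties.
\begin{enumerate}
\item Its coboundary is bounded by a constant.
\item On triangulations of size at most $m$, its values avoid an interval longer than this constant.
\item Its values on the two triangulations lie on opposite sides of this interval.
\end{enumerate}
The first property will follow from the Stokes formula. The other two are the subjects of Sections~\ref{sec:method} and~\ref{sec:example}.

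\subsection{Counting formulas for hyperbolic manifolds}

\subsubsection{Notations and basic notions}

Let $N=\Gamma\backslash\HH$ be an oriented hyperbolic $3$-manifold of finite volume. We write $\Hb$ for the union of $\HH$ and its sphere at infinity $\CC\cup\{\infty\}$.

It is convenient to draw triangulations in $N$ by means of their dual $2$-complexes. A \textit{skeleton} is a compact special polyhedron $T\subset N$ in the sense of \cite[Chapter~1]{Matveev}: it is made of open discs, of open arcs along which three sheets meet, and of true vertices where four arcs meet. We keep the dual vocabulary. A true vertex is called a \textit{tetrahedron}, the four local complementary regions at that vertex are its \textit{corners}, and an arc is a \textit{face} along which two tetrahedra are glued. The orientation of $N$ orients the tetrahedra coherently.

When $N$ is closed, its triangulations are the duals of the skeleta whose complement is a union of open balls, with one ball for each vertex. When $N$ is cusped, its ideal triangulations are the duals of its special spines. In these two cases we use the same name for the skeleton and for its dual. A Pachner move modifies the skeleton inside a ball, so every sequence of moves can be carried out in $N$.

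Let $\tilde T$ be the preimage of $T$ in $\HH$. The components of $\HH\setminus\tilde T$ are called \textit{regions}.

\begin{definition}[flags, decorations, labels]
A \textit{flag} is a tetrahedron with its corners numbered $0,1,2,3$. It is \textit{positive} if the numbering agrees with the orientation. The flag $s_if$ is obtained from $f$ by crossing the face opposite to corner $i$, the other three corners keeping their numbers.

A \textit{decoration} of $T$ is a $\Gamma$-equivariant map from the set of regions to $\Hb$. It is \textit{ideal} if its values lie at infinity. It assigns to each flag $f$ of $\tilde T$ a \textit{label} $x(f)\in(\Hb)^4$.
\end{definition}

The $s_i$ are involutions which commute with $\Gamma$ and exchange positive and negative flags. Hence every word in $s_0,\dots,s_3$ permutes the flags of $\tilde T$, and also the $24|T|$ flags of $T$.

A decoration is carried along by Pachner moves. The only choice occurs at a $1$--$4$ move, where we give the new orbit of regions an arbitrary equivariant ideal value.

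\begin{definition}[formulas, germs]
A \textit{formula} is an alternating $\Gamma$-invariant function $F:(\Hb)^4\to\RR$. Its value on a decorated skeleton is
$$\pair FT=\sum_t F(x(f_t)),$$
where $t$ runs over the tetrahedra of $T$, and $f_t$ is a positive flag on a lift of $t$. Its \textit{coboundary} is
$$dF(x_0,\dots,x_4)=\sum_{i=0}^4(-1)^iF(x_0,\dots,\widehat{x_i},\dots,x_4).$$
A lift of the ball in which a move $T\rightsquigarrow T'$ takes place meets five local regions in all. The \textit{germ} of the move is the $5$-tuple of their values, ordered as in the next proof.
\end{definition}

\subsubsection{Stokes formula}

\begin{theorem}[Stokes formula]\label{thm:stokes}
If $\gamma$ is the germ of a move $T\rightsquigarrow T'$, then for every formula $F$,
$$\pair F{T'}-\pair FT=dF(\gamma).$$
\end{theorem}

\begin{proof}
The tetrahedra outside the ball keep their labels, so their contributions cancel. The new tetrahedra, together with the removed ones taken with the opposite orientation, form the oriented boundary of a $4$-simplex whose vertices are the five local regions. We order the germ according to the orientation of this simplex.
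\end{proof}

\subsubsection{Closed formulas and the deficit}

For $x\in(\Hb)^4$, let $\chi_x$ be the indicator function of the convex hull of $x$, multiplied by the sign of its orientation; it is zero if the hull is flat. Put $\vol(x)=\int_{\HH}\chi_x$. We recall from \cite[Chapters~6 and~7]{Thurston} that $|\vol(x)|\le v_3$, the volume of a regular ideal tetrahedron. For four distinct ideal points, $\vol(x)$ is a continuous function of the cross ratio. It tends to $0$ when the cross ratio degenerates, and it equals $v_3$ only for positively oriented regular tetrahedra.

\begin{definition}
A decorated skeleton $T$ has \textit{degree one} if $\sum_t\chi_{x(f_t)}=1$ almost everywhere, where $t$ now runs over the tetrahedra of $\tilde T$. Its \textit{deficit} is then
$$D(T)=\sum_{t\in T}\Bigl(1-\frac{\vol(t)}{v_3}\Bigr)=|T|-\frac{\vol(N)}{v_3},$$
where $\vol(t)=\vol(x(f_t))$. Every term of this sum is non-negative.
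\end{definition}

\begin{lemma}\label{lem:degree}
Pachner moves preserve the property of having degree one. If $N$ is closed, then every decorated triangulation of $N$ has degree one.
\end{lemma}

\begin{proof}
For a bounded measurable $\Gamma$-invariant function $\varphi$ on $\HH$, consider the formula $F_\varphi(x)=\int\varphi\chi_x$. Having degree one means that $\pair{F_\varphi}T=\int_N\varphi$ for all $\varphi$. In the Klein model, hulls are Euclidean simplices, so the alternating sum of the five functions $\chi$ attached to a $5$-tuple vanishes almost everywhere. Thus $dF_\varphi=0$, and the first claim follows from Theorem~\ref{thm:stokes}.

Now let $T$ triangulate a closed manifold. Each flag of $T$ gives a $\Gamma$-orbit of $4$-tuples of regions. The signed sum of these orbits is a cycle, because the $i$-th faces of $f$ and $s_if$ cancel. Its images under two decorations differ by a boundary, given by the usual prism operator. Hence $\pair{F_\varphi}T$ does not depend on the decoration. For a decoration with values in $\HH$, the straight simplices define a map $N\to N$ homotopic to the identity, and so $\pair{F_\varphi}T=\int_N\varphi$.
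\end{proof}

\section{General method for producing barriers}\label{sec:method}

From now on, all decorations are ideal.

\subsection{Regular and almost regular tetrahedra}

Let $G$ be the full isometry group of $\HH$, and let $\cX$ be the manifold of $4$-tuples of distinct ideal points. The group $G\times\mathfrak S_4$ acts properly on $\cX$. We fix an invariant Riemannian metric, with distance function $\dist$.

The regular $4$-tuples form a closed submanifold $\cR\subset\cX$, on which $G$ acts simply transitively. For $x\in\cR$, let $s_ix$ be the image of $x$ under the reflection in the face opposite to $x_i$. The maps $s_i:\cR\to\cR$ commute with $G$. The first lemma says that two nearby regular tetrahedra drift apart under a suitable sequence of reflections.

\begin{lemma}\label{lem:drift}
There are constants $b>1$, $\lambda\ge100b^3$, $\delta_0>0$, and three words $w_1,w_2,w_3$ in $s_0,\dots,s_3$, with the following properties. Let $x,y\in\cR$ be at distance $\rho\le\delta_0$.
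\begin{enumerate}
\item For all $j$, $\dist(s_jx,s_jy)\le b\rho$.
\item There is an $i\in\{1,2,3\}$ such that, for all $k\ge0$ with $\lambda^k\rho\le\delta_0$,
$$b^{-1}\lambda^k\rho\le\dist(w_i^kx,w_i^ky)\le b\lambda^k\rho.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $o\in\cR$ and a norm on the Lie algebra of $G$. If $\delta_0$ is small, we may assume that $y=o$ and $x=\exp(X)o$ with $X$ small. For small $X$, the quantities $|X|$ and $\dist(\exp(X)o,o)$ agree up to a bounded factor.

For a word $w$, define $\gamma_w\in G$ by $wo=\gamma_w^{-1}o$. Then $\gamma_{w^k}=\gamma_w^k$, and
$$\dist(wx,wy)=\dist\bigl(\exp(\Ad(\gamma_w)X)\,o,\;o\bigr).$$
This gives the first claim.

The $\gamma_w$ form the group generated by the reflections in the faces of $o$, which is a lattice. Choose in it three conjugate orientation-preserving loxodromic elements $\gamma_{w_1},\gamma_{w_2},\gamma_{w_3}$ with distinct repelling fixed points. In a suitable coordinate, $\gamma_{w_i}$ is $z\mapsto\mu z$, where $\lambda=|\mu|>1$ does not depend on $i$. Regard $X$ as a vector field $(a_0+a_1z+a_2z^2)\partial_z$. Then $\Ad(\gamma_{w_i})$ multiplies its three coefficients by $\mu$, $1$ and $\mu^{-1}$, and $a_0$ is the value of $X$ at the repelling point.

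A non-zero $X$ has at most two zeros. By compactness of the unit sphere, there is therefore an $i$ for which $|a_0|$ is at least a fixed multiple of $|X|$. For this $i$, the quantities $|\Ad(\gamma_{w_i})^kX|$ and $\lambda^k|X|$ agree up to a bounded factor for all $k\ge0$. This gives the second claim, for a suitable $b$ and a small $\delta_0$. Finally, replacing the $w_i$ by a common power makes $\lambda$ as large as we wish without changing $b$.
\end{proof}

We decrease $\delta_0$ once and for all so that the following also holds, as it does by continuity and homogeneity.
\begin{itemize}
\item[$(*)$] If $\dist(x,\cR)\le\delta_0$ and $\dist(x,y)\le4\delta_0$, then the hulls of $x$ and $y$ overlap in a volume at least $v_3/2$, and $y$ is not a non-trivial reordering of $x$.
\end{itemize}

A tetrahedron $t$ of a decorated skeleton is called \textit{$\eta$-regular} if $\vol(t)>v_3-\eta$.

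\begin{lemma}\label{lem:approx}
For all $r\ge0$ and $\theta>0$, there is an $\eta\in(0,v_3)$ with the following property. Let $f$ be a flag of $\tilde T$ such that all tetrahedra reached from $f$ by crossing at most $r$ faces are $\eta$-regular. Then there is an $x\in\cR$ such that
$$\dist(x(wf),wx)<\theta\quad\text{for all words $w$ of length at most $r$.}$$
\end{lemma}

\begin{proof}
As $\eta\to0$, the cross ratio of a flag on an $\eta$-regular tetrahedron tends to one of the two regular values, and the sign of the flag determines which one. After applying an isometry, we may thus assume that $x(f)$ tends to a fixed $x\in\cR$. The label $x(s_if)$ is determined by its cross ratio and by the three points that it shares with $x(f)$. Since $s_if$ and $f$ have opposite signs, $x(s_if)$ tends to $s_ix$. The claim follows by induction on the length of $w$.
\end{proof}

\subsection{The formula $\alpha$}

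Fix $h\in(0,1]$. We choose successively
$$K=\lceil10^4/h\rceil,\qquad\delta=\frac{\delta_0}{3b\lambda^K},\qquad\theta=\frac{\delta}{100b^2},\qquad r=K\max_i\operatorname{length}(w_i),$$
and then $\eta$ as in Lemma~\ref{lem:approx}. These constants depend only on $h$.

\begin{definition}[sound and deep tetrahedra]
A tetrahedron $t$ of $\tilde T$ is \textit{sound} if it is $\eta$-regular, and no label of another $\eta$-regular tetrahedron of $\tilde T$ lies within $4\delta_0$ of a label of $t$. It is \textit{deep} if all tetrahedra reached from $t$ by crossing at most $r$ faces are sound, including $t$ itself.
\end{definition}

These notions are $\Gamma$-invariant, and we always count tetrahedra modulo $\Gamma$. By $(*)$, distinct flags on sound tetrahedra have labels more than $4\delta_0$ apart.

\begin{lemma}\label{lem:deep}
Put $C_0=5^r(v_3/\eta+4)$. If $T$ has degree one, then at most $C_0D(T)$ of its tetrahedra are not deep.
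\end{lemma}

\begin{proof}
At most $v_3D(T)/\eta$ tetrahedra fail to be $\eta$-regular. Let $m_+$ and $m_-$ be the multiplicities with which the hulls of positive and of negative volume cover $N$. Then $m_+=1+m_-$. At most $D(T)$ tetrahedra have negative volume, so
$$\int_{\{m_+\ge2\}}m_+\le2\int_Nm_-\le2v_3D(T).$$
By $(*)$, each $\eta$-regular tetrahedron that is not sound contributes at least $v_3/2$ to the left-hand side. Hence there are at most $4D(T)$ of those. Finally, at most $5^r$ tetrahedra can be reached from a given one by crossing at most $r$ faces.
\end{proof}

A skeleton $A$ of size $n$ has \textit{expansion at least $h$} if every set $Z$ of its tetrahedra is glued to its complement along at least $h\min(|Z|,n-|Z|)$ faces. For the rest of this section, we fix such a skeleton $A$, with a decoration of degree one.

\begin{definition}
Let $\cS\subset\cX$ be the set of labels of the flags on sound tetrahedra of $\tilde A$. Set
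$$\alpha(x)=\begin{cases}\operatorname{sign}\vol(x)&\text{if $x\in\cX$ and $\dist(x,\cS)\le\delta$,}\\0&\text{otherwise.}\end{cases}$$
\end{definition}

Since $\cS$ is invariant under $\Gamma\times\mathfrak S_4$, this is a formula. Clearly $|d\alpha|\le5$.

Let $T$ be another decorated skeleton of degree one. A tetrahedron $t$ of $\tilde T$ is \textit{marked} if its labels lie within $\delta$ of $\cS$. For each flag $f$ on $t$, there is then a unique flag $f'$ on a sound tetrahedron of $\tilde A$ with $\dist(x(f),x(f'))\le\delta$. The tetrahedron of $f'$ does not depend on $f$, and is called the \textit{partner} of $t$. Two different sound tetrahedra of $\tilde T$ cannot have the same partner, since their labels would be within $2\delta$ of each other.

A marked tetrahedron is \textit{stable} if it is deep, its partner is deep, and $\dist(x(f),x(f'))<\delta/(2b)$.

\begin{lemma}\label{lem:stable}
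If $f$ is a flag on a stable tetrahedron, then $s_jf$ lies on a sound marked tetrahedron, and $(s_jf)'=s_jf'$.
\end{lemma}

\begin{proof}
Both $s_jf$ and $s_jf'$ lie on sound tetrahedra. Apply Lemma~\ref{lem:approx} to $f$ and to $f'$, and then the first part of Lemma~\ref{lem:drift}. The labels of $s_jf$ and $s_jf'$ are at distance at most $b\bigl(\delta/(2b)+2\theta\bigr)+2\theta<\delta$.
\end{proof}

\subsection{The gap}

Put $\Delta=D(A)+D(T)$. Let $U$ be the number of unmarked tetrahedra of $T$, and $E$ the number of those which are marked but not stable. A tetrahedron can be almost regular, and thus cost almost nothing in volume, while being barely close enough to $\cS$ to be marked. The next lemma shows that such tetrahedra are rare, because each of them gives rise to many unmarked ones.

\begin{lemma}\label{lem:shell}
One has $E\le C_0\Delta+hU/100$.
\end{lemma}

\begin{proof}
At most $C_0D(T)$ marked tetrahedra are not deep. At most $C_0D(A)$ are deep with a partner that is not deep, since sound tetrahedra have distinct partners. Let $E'$ be the number of remaining unstable marked tetrahedra, and choose a flag $f$ on each. It satisfies
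$$\delta/(2b)\le\dist(x(f),x(f'))\le\delta.$$
Lemma~\ref{lem:approx}, applied to $f$ and $f'$, gives $x,y\in\cR$ at a distance $\rho\in[\delta/(3b),2\delta]$. Let $i$ be the index given by Lemma~\ref{lem:drift}. For $1\le k\le K$, we obtain
$$\dist\bigl(x(w_i^kf),x(w_i^kf')\bigr)\in I_k=\Bigl[\frac{\lambda^k\delta}{4b^2},\;3b\lambda^k\delta\Bigr].$$
By the choice of $\lambda$ and $\delta$, the intervals $I_1,\dots,I_K$ are disjoint and contained in $(\delta,\delta_0]$.

The label $x(w_i^kf')$ belongs to $\cS$, because the partner is deep. The points of $\cS$ are more than $4\delta_0$ apart, so it is the point of $\cS$ nearest to $x(w_i^kf)$. Therefore
$$\dist(x(w_i^kf),\cS)\in I_k.$$
In particular $w_i^kf$ lies on an unmarked tetrahedron, and it determines $k$.

The same index $i$ occurs for at least $E'/3$ of the chosen flags. Since $w_i$ is a permutation, the map $(f,k)\mapsto w_i^kf$ is injective on these. Hence $KE'/3\le24U$, which gives $E'\le72U/K\le hU/100$.
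\end{proof}

Set
$$\varepsilon=\frac h{100(C_0+1)},\qquad C=\frac{8(C_0+1)}h.$$
We call $T$ \textit{admissible} if it has degree one and $\Delta\le\varepsilon n$. A set $Z$ of tetrahedra of $A$ \textit{embeds} in $T$ if there is an injection from $Z$ to the tetrahedra of $T$, with an identification of corners, that preserves all gluings between tetrahedra of $Z$.

\begin{theorem}\label{thm:gap}
An admissible skeleton $T$ is of one of the following two types.
\begin{description}
\item[Type 0:] $|\pair\alpha T|\le n/10$.
\item[Type 1:] $|\pair\alpha T-n|\le n/10$. In this case, a set of at least $n-C\Delta$ tetrahedra of $A$ embeds in~$T$.
\end{description}
If $A$ itself is admissible, then it is of type $1$.
\end{theorem}

\begin{proof}
We have $U\le|T|=n+D(T)-D(A)\le n+\Delta$. By Lemma~\ref{lem:shell},
\begin{equation}\label{eq:E}
E\le(C_0+1)\Delta+\frac{hn}{100}\le\frac{hn}{50}.
\end{equation}
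Let $Z$ be the set of partners of the stable tetrahedra. It is in bijection with the set of stable tetrahedra, and each of these contributes $+1$ to $\pair\alpha T$. Thus
$$\bigl|\pair\alpha T-|Z|\bigr|\le E.$$
By Lemma~\ref{lem:stable}, a tetrahedron outside $Z$ which is adjacent to $Z$ is the partner of an unstable marked tetrahedron. So at most $4E$ faces separate $Z$ from its complement, and the expansion of $A$ gives
$$\min(|Z|,n-|Z|)\le4E/h.$$
By \eqref{eq:E}, $E+4E/h\le n/10$. This proves the alternative, type $1$ being the case $n-|Z|\le4E/h$.

In that case we have the better bound $U\le|T|-|Z|\le\Delta+4E/h$. Using Lemma~\ref{lem:shell} again,
$$E\le(C_0+1)\Delta+E/25.$$
Hence $E\le2(C_0+1)\Delta$ and $n-|Z|\le C\Delta$.

It remains to see that $Z$ embeds. Let $f$ lie on a stable tetrahedron, and suppose that $s_jf'$ lies on a tetrahedron $\tau$ of $Z$. By Lemma~\ref{lem:stable}, $s_jf$ lies on a sound tetrahedron with partner $\tau$, and $(s_jf)'=s_jf'$. There is only one such tetrahedron, namely the stable one. So the bijection preserves gluings.

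Finally, every sound tetrahedron of $A$ contributes $+1$ to $\pair\alpha A$. Hence $\pair\alpha A\ge n-2C_0D(A)$, which exceeds $n/10$ if $A$ is admissible.
\end{proof}

\begin{corollary}\label{cor:type}
Assume that $n\ge7$.
\begin{enumerate}
\item The type is constant along any sequence of Pachner moves through admissible skeleta.
\item For a triangulation of a closed manifold, admissibility and type do not depend on the decoration.
\end{enumerate}
\end{corollary}

\begin{proof}
By the Stokes formula, a move changes $\pair\alpha T$ by at most $5$. The two ranges in Theorem~\ref{thm:gap} are $4n/5>5$ apart, whence the first claim.

For the second, Lemma~\ref{lem:degree} shows that admissibility depends only on the size. The space of ideal decorations is a product of spheres, one for each vertex, so it suffices to show that the type is locally constant. Under a small perturbation, a stable tetrahedron still contributes $+1$, and an unmarked tetrahedron with four distinct points in its label still contributes $0$. The other tetrahedra number at most $E+D(T)\le3n/100$, by \eqref{eq:E}. So $\pair\alpha T$ changes by at most $6n/100$, and the type is unchanged.
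\end{proof}

\subsection{Some remarks and questions}

\subsubsection*{Uniformity of the constants}
The constants $\varepsilon$ and $C$ depend only on $h$. In particular, they do not depend on the injectivity radius of $N$. This is what allows us to apply the theorem to a whole sequence of Dehn fillings. We have not tried to estimate them.

\subsubsection*{Triangulations of a fixed manifold}
Admissible triangulations have size close to $\vol(N)/v_3$, so the method gives only a bounded barrier in any one manifold. It says nothing about the following question.

\begin{question}
Does the sphere $\mathbb S^3$ have $k$-hard triangulations for every $k$?
\end{question}

\section{Congruence manifolds}\label{sec:example}

We now construct cusped manifolds with two regular ideal triangulations $A$ and $B$, the first of which is an expander. This gives Theorem~B at once. The two triangulations have very different vertex links, and as a result Dehn filling is cheaper for $B$ than for anything that resembles $A$. This gives Theorem~A.

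\subsection{Two regular triangulations}

Let $\zeta=e^{i\pi/3}$ and $\cO=\ZZ[\zeta]$. Let $\cA$ be the tessellation of $\HH$ by regular ideal tetrahedra that contains $(\infty,0,1,\zeta)$. We use the following classical facts (see \cite{FGGTV}). The group $\PSL_2(\cO)$ is a lattice and preserves $\cA$. It acts transitively on the set $\QQ(\zeta)\cup\{\infty\}$ of vertices of $\cA$. The link of $\infty$ is the equilateral triangulation of $\CC$ with vertex set $\cO$. For non-zero $\beta\in\cO$, we write $L(\beta)$ for the triangulated torus $\CC/\beta\cO$, which has $2|\beta|^2$ triangles.

Let $p\ge43$ be one of the infinitely many primes congruent to $1$ mod $3$. Choose $\varpi\in\cO$ with $|\varpi|^2=p$, so that $\cO/\varpi\cO=\FF_p$. Let $\Pi$ be the kernel of the surjection $\PSL_2(\cO)\to\PSL_2(\FF_p)$. It is torsion-free, because elliptic elements have trace $0$ or $\pm1$, while traces in $\Pi$ are congruent to $\pm2$. For $g=\left(\begin{smallmatrix}\varpi&0\\0&1\end{smallmatrix}\right)$, we have $g^{-1}\Pi g\subset\PSL_2(\cO)$, so $\Pi$ also preserves $g\cA$. The manifold $M=\Pi\backslash\HH$ thus has two regular ideal triangulations
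$$A=\Pi\backslash\cA\qquad\text{and}\qquad B=\Pi\backslash g\cA.$$

\begin{lemma}\label{lem:links}
The manifold $M$ has $(p^2-1)/6$ cusps, and both $A$ and $B$ have size
$$n=p(p^2-1)/12.$$
Every vertex link of $A$ is $L(\varpi)$. Every vertex link of $B$ is $L(1)$ or $L(\varpi^2)$, and the latter occurs at most $p/6$ times.
\end{lemma}

\begin{proof}
The six units of $\cO$ are distinct mod $\varpi$. So the stabilizer of $\infty$ in $\Pi$ consists of the translations by $\varpi\cO$, and the stabilizer in $\PSL_2(\cO)$ has an image of order $3p$ in $\PSL_2(\FF_p)$. Since $\Pi$ is normal, this gives the number of cusps and the links of $A$. The links have $4n$ triangles in all, which gives $n$. The size of $B$ is the same, by volume.

Represent a cusp by a primitive vector $v=(v_1,v_2)\in\cO^2$. Its stabilizer in $\Pi$ consists of the maps $u\mapsto u+t\det(v,u)\,v$ with $t\in\varpi\cO$. Conjugating by $g^{-1}$ gives
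$$u\mapsto u+t\varpi\det(g^{-1}v,u)\,g^{-1}v.$$
If $\varpi$ divides $v_1$, then $g^{-1}v$ is primitive, and the link in $B$ is $L(\varpi^2)$. Otherwise $\varpi g^{-1}v=(v_1,\varpi v_2)$ is primitive, and the link is $L(1)$. The first case occurs at most $4n/(2p^2)\le p/6$ times.
\end{proof}

\begin{lemma}\label{lem:expander}
There is an $h\in(0,1]$, independent of $p$, such that $A$ has expansion at least $h$.
\end{lemma}

\begin{proof}
By Selberg's theorem, the Cayley graphs of the groups $Q=\PSL_2(\FF_p)$ with respect to $u_1=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $u_2=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ have edge expansion bounded away from zero \cite[Section~4.4]{Lubotzky}.

Fix a tetrahedron $\tau_0$ of $\cA$. Fix paths in the dual graph from $\tau_0$ to $u_1\tau_0$, to $u_2\tau_0$, and to a representative of each of the finitely many $\PSL_2(\cO)$-orbits of tetrahedra. The group $Q$ acts on $A$, and the stabilizers of tetrahedra have order at most $12$. So each face of $A$ is crossed by a bounded number of $Q$-translates of these paths.

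Let $Z$ be a set of tetrahedra, separated from its complement by $e$ faces, and put $Y=\{q\in Q:q\tau_0\in Z\}$. Only $O(e)$ translated paths cross these faces. Hence only $O(e)$ edges of the Cayley graph leave $Y$. After replacing $Z$ by its complement if necessary, we get $|Y|=O(e)$. Each tetrahedron of $Z$ is the end of the translate of a path by some $q\in Q$. Either $q\in Y$, or this translate crosses one of the $e$ faces. Thus $|Z|=O(e)$, with a constant independent of $p$.
\end{proof}

From now on, $\varepsilon$ and $C$ are the constants associated with this $h$.

\begin{proof}[Proof of Theorem B]
Both $A$ and $B$ are minimal, since an ideal triangulation of $M$ has at least $\vol(M)/v_3=n$ tetrahedra \cite{Thurston,FGGTV}. Apply Section~\ref{sec:method} to the manifold $M$, with $A$ decorated by its own ideal vertices. Then $A$ has degree one and $D(A)=0$, so $A$ is of type~$1$.

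Suppose that a sequence of moves leads from $A$ to a triangulation $T$ isomorphic to $B$, through sizes at most $(1+\varepsilon)n$. By Lemma~\ref{lem:degree}, all its terms are admissible. By Corollary~\ref{cor:type}, $T$ is of type $1$. But $\Delta=0$ for $T$, so the whole of $A$ embeds in $T$ by Theorem~\ref{thm:gap}. Hence $A$ and $B$ are isomorphic, which contradicts Lemma~\ref{lem:links}.
\end{proof}

\subsection{Closing the cusps}

Choose a shortest slope on each cusp torus of $M$, and let $N$ be the closed manifold obtained by Dehn filling along these slopes. We use the following theorem of D.~Futer, E.~Kalfagianni and J.~Purcell \cite[Theorem~1.1]{FKP}. If the filling slopes have length at least $\ell>2\pi$ on disjoint horoball neighbourhoods of the cusps, then the filled manifold is hyperbolic, with volume at least $(1-4\pi^2/\ell^2)^{3/2}\vol(M)$.

The $\PSL_2(\cO)$-translates of the open horoball of height $1$ are pairwise disjoint or equal. On their boundaries, our slopes have length $\sqrt p>2\pi$. So $N$ is hyperbolic, and
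\begin{equation}\label{eq:vol}
n-\frac{\vol(N)}{v_3}\le\frac{6\pi^2n}p\le5p^2.
\end{equation}

We now regard the spines $A$ and $B$ of $M$ as skeleta in $N$. Their complements are unions of open solid tori. The stabilizer of a region is therefore cyclic, so it fixes a point at infinity. Choosing such points equivariantly gives ideal decorations of $A$ and $B$, which we fix.

\begin{lemma}\label{lem:fill}
For $S=A,B$, there is a decorated triangulation $T_S$ of $N$ with $(p^2-1)/6$ vertices, whose tetrahedra are those of $S$, with the same labels, together with tetrahedra whose labels have a repeated point. Moreover,
$$|T_A|\le n+p^{5/2}\qquad\text{and}\qquad|T_B|\le n+p^2.$$
\end{lemma}

\begin{proof}
In a link $L(\beta)$, the filling slope is given by $\beta$ times a unit. Represent it by a shortest edge cycle, which has at most $2|\beta|/\sqrt3$ edges. This cycle is simple. Otherwise it would split into two cycles, both essential by minimality, and each would have at least $|\beta|$ edges.

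Vertices of the link correspond to sides of the $2$-cells of $S$. The cycle thus defines a curve in $S$, which crosses a triple line once for each edge, and runs along a chord of a $2$-cell for each vertex. Put these curves in general position, and attach along each of them a meridian disc of its solid torus. Call the result $T_S$.

Each $2$-cell of $S$ contains at most one chord from each side, and we may assume that these chords cross at most once. So the $2$-cells are cut into discs. Every curve meets a triple line, so there is no closed triple curve without a true vertex. Hence $T_S$ is special. Its complement consists of one open ball for each cusp, so it is a triangulation of $N$.

The new true vertices are the crossings of the curves with triple lines and with each other. Their number is at most $3/2$ times the total number of edges of the cycles, hence at most $2\sum|\beta|$. By Lemma~\ref{lem:links}, $\sum|\beta|$ is at most $p^{5/2}/6$ for $A$, and at most $p^2/3$ for $B$.

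Give each new region the value of the old region that contains it. The old tetrahedra keep their labels. A new one lies on the boundary of a meridian disc, and its corners on the two sides of this disc receive the same value.
\end{proof}

By Lemma~\ref{lem:degree}, $T_A$ has degree one. The added tetrahedra are flat, so $A$ has degree one in $N$ as well, and $D(A)\le5p^2$ by \eqref{eq:vol}. We may therefore apply Section~\ref{sec:method} to $N$, with reference skeleton $A$. In what follows $p$ is large, and implied constants do not depend on $p$.

\begin{lemma}\label{lem:onevertex}
The manifold $N$ has one-vertex triangulations $T_A^1$ and $T_B^1$, of sizes $n+O(p^{5/2})$ and $n+O(p^2)$ respectively. Both $T_A$ and $T_A^1$ are admissible and of type $1$.
\end{lemma}

\begin{proof}
We use the arch construction (\cite[Chapter~1]{Matveev}, see also \cite{RST}). Given a $2$-cell that separates two different complementary balls, it modifies the skeleton in a small ball near an edge of that $2$-cell, so as to join the two balls by a tube. The result is again special. It keeps all the old true vertices and has one more. We insert arches along the edges of a spanning tree in the $1$-skeleton of the triangulation $T_S$. This gives $T_S^1$, at a cost of $O(p^2)$ tetrahedra.

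The deficits of $A$, $T_A$ and $T_A^1$ are $O(p^{5/2})$, while $n\sim p^3/12$. So all three are admissible. By Lemma~\ref{lem:fill}, $\pair\alpha{T_A}=\pair\alpha A$, and hence $T_A$ is of type $1$.

By Corollary~\ref{cor:type}, $T_A$ is still of type $1$ for a decoration that is constant on each lift of the spanning tree. Such a decoration passes to $T_A^1$, and the old tetrahedra keep their labels. So $\pair\alpha{T_A^1}\ge9n/10-O(p^2)$, and $T_A^1$ is of type $1$.
\end{proof}

\subsection{Triangulations of type $1$ are not minimal}

A triangulation of type $1$ contains most of $A$. But its vertex links are spheres, while those of $A$ are tori with no short essential curve. This forces a definite loss at every cusp.

\begin{proposition}\label{prop:lower}
If $T$ is an admissible triangulation of $N$ of type $1$, then
$$D(T)\ge\frac{p^{5/2}}{30C}-5p^2.$$
\end{proposition}

\begin{proof}
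Let $Z$ be the set given by Theorem~\ref{thm:gap}. Call a triangle in a link of $A$ \textit{missing} if its tetrahedron is not in $Z$.

\medskip\noindent\textbf{Claim:} each link of $A$ has at least $\frac{\sqrt3}2\sqrt p$ missing triangles.

\medskip
The closed geodesics of $L(\varpi)$ in the direction $\varpi$ are parametrized by a circle of length $\frac{\sqrt3}2\sqrt p$. Those that meet a given triangle form an arc of length at most $1$. If the claim fails, some of these geodesics avoid all missing triangles and all vertices. The same is true in the direction $\zeta\varpi$. We thus get two closed curves that cross exactly once, and we may assume that they do so in the interior of a triangle.

These curves use only tetrahedra of $Z$ and gluings between them. The embedding of $Z$ carries them to two closed curves in a vertex link of $T$ that cross transversally exactly once. This is impossible on a sphere, and the claim follows.

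Each tetrahedron has four corners. Summing over the cusps, we get
$$C\Delta\ge n-|Z|\ge\frac14\cdot\frac{p^2-1}6\cdot\frac{\sqrt3}2\sqrt p\ge\frac{p^{5/2}}{30}.$$
Since $\Delta\le D(T)+5p^2$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem A]
Among the admissible one-vertex triangulations of $N$ of type $1$, let $T$ be one of least size. It exists by Lemma~\ref{lem:onevertex}, and $D(T)=O(p^{5/2})$. In particular $|T|\sim n\sim p^3/12$.

By \eqref{eq:vol} and Lemma~\ref{lem:onevertex}, $D(T_B^1)=O(p^2)$. So Proposition~\ref{prop:lower} gives
$$|T|-|T_B^1|=D(T)-D(T_B^1)\ge\frac{p^{5/2}}{30C}-O(p^2),$$
which is the first assertion.

Now consider a sequence of Pachner moves that starts at $T$ and never exceeds the size $|T|+\varepsilon n/2$. Each of its terms has $\Delta\le\varepsilon n/2+O(p^{5/2})\le\varepsilon n$, and is therefore admissible. By Corollary~\ref{cor:type}, each is of type $1$. By the choice of $T$, none is a smaller one-vertex triangulation. Since $\varepsilon n/2\ge\varepsilon|T|/4$, this is the second assertion.

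For the version without restriction on the vertices, choose $T$ of least size among all admissible triangulations of type $1$. The rest of the argument is the same.
\end{proof}

\begin{remark}
The triangulation $T_A^1$ is explicit, and it can be used to generate hard triangulations. Starting from it, pass to a smaller one-vertex triangulation whenever this is possible with at most $\varepsilon n/2$ extra tetrahedra. The type remains $1$ throughout. By Proposition~\ref{prop:lower}, the process therefore stops at a triangulation larger than $T_B^1$, which is $\lfloor\varepsilon n/2\rfloor$-hard.
\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{Burton1} B.~A. Burton. The Pachner graph and the simplification of $3$-sphere triangulations. In \textit{Proc. 27th Annual Symposium on Computational Geometry}, 153--162. ACM, 2011.

\bibitem{Burton2} B.~A. Burton. Simplification paths in the Pachner graphs of closed orientable $3$-manifold triangulations. arXiv:1110.6080, 2011.

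\bibitem{EskinMargulis} A.~Eskin and G.~Margulis. Recurrence properties of random walks on finite volume homogeneous manifolds. In \textit{Random Walks and Geometry}, 431--444. De Gruyter, 2004.

\bibitem{FGGTV} E.~Fominykh, S.~Garoufalidis, M.~Goerner, V.~Tarkaev and A.~Vesnin. A census of tetrahedral hyperbolic manifolds. \textit{Exp. Math.}, 25:466--481, 2016.

\bibitem{FGM} R.~Frigerio, E.~Grammatica and B.~Martelli. Efficient cycles of hyperbolic manifolds. \textit{Pacific J. Math.}, 332, 2024.

\bibitem{FKP} D.~Futer, E.~Kalfagianni and J.~S. Purcell. Dehn filling, volume, and the Jones polynomial. \textit{J. Differential Geom.}, 78:429--464, 2008.

\bibitem{HeLunel} A.~He and C.~Lunel. Hard knot diagrams and hard triangulations. arXiv:2612.08508, 2026.

\bibitem{Jungreis} D.~Jungreis. Chains that realize the Gromov invariant of hyperbolic manifolds. \textit{Ergodic Theory Dynam. Systems}, 17:643--648, 1997.

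\bibitem{Lubotzky} A.~Lubotzky. \textit{Discrete Groups, Expanding Graphs and Invariant Measures}. Birkh\"auser, 1994.

\bibitem{LMS} C.~Lunel, A.~de~Mesmay and J.~Spreer. Hard diagrams of split links. In \textit{41st International Symposium on Computational Geometry}, LIPIcs 332, 67:1--67:17, 2025.

\bibitem{Matveev} S.~Matveev. \textit{Algorithmic Topology and Classification of $3$-Manifolds}. Springer, second edition, 2007.

\bibitem{Mortier} A.~Mortier. Finite-type $1$-cocycles of knots given by Polyak-Viro formulas. arXiv:1403.3418, 2014.

\bibitem{Nabutovsky} A.~Nabutovsky. Geometry of the space of triangulations of a compact manifold. \textit{Comm. Math. Phys.}, 181:303--330, 1996.

\bibitem{Pachner} U.~Pachner. P.L. homeomorphic manifolds are equivalent by elementary shellings. \textit{European J. Combin.}, 12:129--145, 1991.

\bibitem{Piergallini} R.~Piergallini. Standard moves for standard polyhedra and spines. \textit{Rend. Circ. Mat. Palermo (2) Suppl.}, 18:391--414, 1988.

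\bibitem{PolyakViro} M.~Polyak and O.~Viro. Gauss diagram formulas for Vassiliev invariants. \textit{Internat. Math. Res. Notices}, 11:445--453, 1994.

\bibitem{RST} J.~H. Rubinstein, H.~Segerman and S.~Tillmann. Traversing three-manifold triangulations and spines. \textit{Enseign. Math.}, 65:155--206, 2019.

\bibitem{Thurston} W.~P. Thurston. \textit{The Geometry and Topology of Three-Manifolds}. Lecture notes, Princeton University, 1979.
\end{thebibliography}

\end{document}
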